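\documentclass[10pt]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amssymb,mathtools,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\cM}{\mathcal M}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cU}{\mathcal U}
\newcommand{\cG}{\mathcal G}
\newcommand{\cW}{\mathcal W}
\newcommand{\sP}{\mathsf P}
\newcommand{\eps}{\varepsilon}
\renewcommand{\d}{\mathrm d}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Pf}{Pf}
\DeclareMathOperator{\Cor}{Cor}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\sgn}{sgn}
\newcommand{\step}[1]{\smallskip\noindent\emph{#1}\par}

\title{The optimal energy of Gaussian states in the SYK model}
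\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the asymptotics of the largest energy reached by a fermionic Gaussian state in the Sachdev--Ye--Kitaev model, for every even interaction order $q\ge4$. The limit is given by a Parisi-type formula built from free convolution and the Wasserstein distance. The same formula gives the ground-state energy of mixed $p$-spin Hamiltonians on matrices with a prescribed spectrum. For large $q$, we solve the variational problem, and find that it has one step of replica symmetry breaking.
\end{abstract}

\maketitle

\section{Introduction}

The purpose of this paper is to compute the Hartree--Fock energy of the Sachdev--Ye--Kitaev (SYK) model, that is, the best energy that can be achieved by a state of free fermions. We begin with the definitions. Let $c_1,\ldots,c_{2n}$ be Hermitian operators on $\mathbb C^{2^n}$ with $c_ic_j+c_jc_i=2\delta_{ij}$, and fix an even integer $q=2p\ge4$. For $I=\{i_1<\cdots<i_q\}$, set $C_I:=\mathrm i^{p}c_{i_1}\cdots c_{i_q}$. The SYK Hamiltonian is
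\begin{equation}
\mathsf H_n:=\binom{2n}{q}^{-1/2}\sum_{|I|=q}J_IC_I,
\end{equation}
where the $J_I$ are independent standard Gaussians. A \emph{Gaussian state} is a Gibbs state of a Hamiltonian that is quadratic in the $c_i$, or a limit of such states. We are interested in the large-$n$ behavior of
\begin{equation}
\Lambda_n:=\max\{\tr(\varrho\,\mathsf H_n):\varrho\text{ is a Gaussian state}\}.
\end{equation}

The answer involves the following functional. Let $\cP$ be either the set of probability measures on $\R$ with finite second moment, or the subset of those that are symmetric. We write $\cW$ for the quadratic Wasserstein distance, $\Cor(\mu,\nu)$ for the maximum of $\int xy$ over the couplings of $\mu$ and $\nu$, and $\mu\boxplus\mathsf s_t$ for the free convolution of $\mu$ with the centered semicircle law of variance~$t$. Let $\xi$ be a polynomial of degree at least two with nonnegative coefficients and $\xi(0)=0$, and let $\nu\in\cP$ have second moment one. Let $\cU$ be the set of nondecreasing right-continuous functions $\gamma:[0,1)\to(0,\infty)$ taking finitely many values. For $\gamma\in\cU$, we set
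\begin{equation}\label{e.Psi}
\Psi(\gamma):=\sup\Big\{\Cor(\mu_J,\nu)-\sum_{j=0}^{J-1}\frac{\cW(\mu_j,\rho_j)^2}{2w_j}\Big\}.
\end{equation}
The supremum is over all partitions $0=t_0<\cdots<t_J=1$ and all $\rho_0,\ldots,\rho_{J-1}\in\cP$, with
\begin{equation}\label{e.scheme}
w_j:=\int_{t_j}^{t_{j+1}}\gamma\xi'',\qquad \mu_0:=\mathsf s_{\xi'(0)},\qquad \mu_{j+1}:=\rho_j\boxplus\mathsf s_{\xi'(t_{j+1})-\xi'(t_j)}.
\end{equation}
Finally, we define
\begin{equation}\label{e.E}
\sP(\gamma):=\Psi(\gamma)-\frac12\int_0^1t\xi''(t)\gamma(t)\,\d t,\qquad \mathsf E(\xi,\nu):=\inf_{\gamma\in\cU}\sP(\gamma).
\end{equation}
We denote by $\mathsf e_p$ the value of $\mathsf E(\xi,\nu)$ when $\xi(t)=t^p$, $\nu=\frac12(\delta_{-1}+\delta_1)$, and $\cP$ is the class of symmetric measures. For this class and $\theta\ge0$, we also introduce the one-matrix free energy
\begin{equation}\label{e.g}
g(\theta):=\frac34+\sup_{\mu\in\cP}\Big\{\iint\log|x-y|\,\d\mu(x)\d\mu(y)-\int\Big(\frac{x^2}2-\theta|x|\Big)\d\mu(x)\Big\}.
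\end{equation}
Our main result is the following.

\begin{theorem}\label{t.main}
For every even $q=2p\ge4$, we have, in probability,
\begin{equation}\label{e.main}
\lim_{n\to\infty}n^{\frac q4-1}\Lambda_n=\Big(\frac{q!}{2^{q-1}\,p!}\Big)^{1/2}\mathsf e_p.
\end{equation}
Moreover, there exists $p_0$ such that, for every $p\ge p_0$, the infimum defining $\mathsf e_p$ is attained at a constant function, and
\begin{equation}\label{e.1rsb}
\mathsf e_p=\sqrt p\,\min_{\theta>0}\Big\{\frac{g(\theta)}\theta-\frac{p-1}{2p}\,\theta\Big\}.
\end{equation}
As $p\to\infty$, we have $\mathsf e_p^2=\frac12\log(p\log p)+O(1)$.
\end{theorem}

We do not compute $p_0$. For small $q$, and in particular for $q=4$, we know the limit only through the variational problem~\eqref{e.E}.

The convergence~\eqref{e.main} comes from a statement about spin glasses whose configurations are matrices. Let $\cM$ be one of three real vector spaces of $d\times d$ Hermitian matrices: all of them, the real ones, or the purely imaginary ones. In the last case, $d$ is even and $\cP$ is the class of symmetric measures. In the first two cases, $\cP$ is the full class. We set $N:=\dim\cM$, equip $\cM$ with the scalar product $A\cdot B:=d^{-1}\tr(AB)$ and the norm $|A|:=(A\cdot A)^{1/2}$, and write $\mu_A$ for the empirical spectral measure of $A$. Let $\nu_d$ be the spectral measure of a unit vector of $\cM$, and set
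\[
\cO:=\{\sigma\in\cM:\mu_\sigma=\nu_d\}.
\]
This is a single conjugation orbit of $U(d)$ in the first case, and of $O(d)$ in the other two. Let $H$ be the centered Gaussian polynomial with covariance
\begin{equation}\label{e.cov}
\E[H(\sigma)H(\sigma')]=N^{-1}\xi(\sigma\cdot\sigma').
\end{equation}

\begin{theorem}\label{t.orbit}
If $\cW(\nu_d,\nu)\to0$, then $\E\max_{\cO}H$ converges to $\mathsf E(\xi,\nu)$ as $d\to\infty$.
\end{theorem}

Earlier work on $\Lambda_n$ concerns its order of magnitude. Bravyi, Gosset, K\"onig and Temme~\cite{BGKT} asked whether Gaussian states always capture a constant fraction of the optimal energy of a quartic fermionic Hamiltonian. The SYK model shows that they do not: for $q=4$, the quantity $\Lambda_n$ is of order one, while the top eigenvalue of $\mathsf H_n$ is of order $\sqrt n$~\cite{HTS,HO}. For $q>4$, the upper bound $\Lambda_n=O(n^{1-q/4})$ was proved in~\cite{HSHT}. We refer to~\cite{DKKA,Parekh} for recent work on sparse models and on algorithms. To our knowledge, neither the existence of the limit in~\eqref{e.main} nor its value was known for any $q\ge4$.

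On the side of spin glasses, the Parisi formula~\cite{Guerra,Talagrand} and its zero-temperature version~\cite{AC17} concern Ising spins. Formulas for the free energy are now available for general vector spins and for spherical vector spins~\cite{CHI,Chen}, always with a fixed number of components. In Theorem~\ref{t.orbit}, the rank of a configuration is proportional to $d$, and the one-body problem is a matrix model that does not factorize over coordinates. The identity~\eqref{e.1rsb} should be compared with the Ising case, where infinitely many steps of replica symmetry breaking are needed at zero temperature~\cite{ACZ}. The difference comes from a gap at the origin in the spectrum of the effective field, see Lemma~\ref{l.Gamma}.

The proof has three parts. We first approximate $\E\max H$ by a Parisi functional involving a control problem in dimension $N$. This part adapts a recent method. Conditionally on a sampled configuration, the disorder has a log-concave law, and the Brascamp--Lieb inequality together with a transitive symmetry yields the concentration of the overlap. This idea goes back to Aronow and Lopatto and to Ho (see the account in~\cite{CHI}), and was developed in~\cite{BM,CHI,CCM}. We follow the discrete version of~\cite{CCM}, which relies on the adaptive interpolation of~\cite{BaMa}, and we give the proof in full since those papers do not treat our configuration spaces.

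In the second part, we pass to the limit in the control problem, by alternating free convolutions with displacements of the spectrum. The expression~\eqref{e.Psi} is a time-discrete relative of the action functional in~\cite{Matytsin,GZ}. Related control problems are studied in~\cite{BLS,GJNP}. In the third part, we certify that a constant $\gamma$ is optimal by means of a single martingale, in the spirit of~\cite{Mourrat}.

\medskip
\noindent\textbf{Organization of the paper.} Section~\ref{s.finite} contains the approximate Parisi formula in finite dimension, and Section~\ref{s.limit} identifies the limit of the control problem. In Section~\ref{s.proof}, we prove Theorem~\ref{t.orbit} and~\eqref{e.main}, as well as the analogous statement for Slater determinants. Section~\ref{s.1rsb} treats large $q$.

\section{A Parisi formula in finite dimension}\label{s.finite}

In this section, $\cM$ is any Euclidean space of dimension $N$, and $\cO$ is the orbit of a unit vector under a compact group of linear isometries. We write $P$ for the invariant probability measure on $\cO$, and $H$ satisfies~\eqref{e.cov}. Constants $C$ depend only on $\xi$. The outcome of the section is Proposition~\ref{p.finite}.

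\subsection{The control problem}
Let $B$ be a standard Brownian motion in $\cM$, and $W:=B/\sqrt N$. For a $1$-Lipschitz function $f$ on $\cM$ and a step function $\gamma\ge0$, we set
\begin{equation}\label{e.V}
V(f,\gamma):=\sup_u\E\Big[f(X_1)-\frac12\int_0^1\gamma\xi''|u|^2\Big],\qquad X_t:=W_{\xi'(t)}+\int_0^t\gamma\xi''u.
\end{equation}
The supremum is over the square-integrable processes $(u_t)_{t\le1}$ that are progressively measurable for the filtration of $(W_{\xi'(t)})_{t\le1}$. We define $\varphi(1,\cdot):=f$ and, going backward over the intervals $[t',t'')$ on which $\gamma$ equals a constant $m$,
\begin{equation}\label{e.phi}
\varphi(t,x):=\frac1{Nm}\log\E\exp\Big(Nm\,\varphi\big(t'',x+W_{\xi'(t'')-\xi'(t)}\big)\Big),\qquad t\in[t',t'').
\end{equation}
This is read as a plain expectation when $m=0$. The following representation is due to Auffinger and Chen~\cite{AC15,AC17} in dimension one.

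\begin{lemma}[Optimal control]\label{l.control}
We have $V(f,\gamma)=\E\varphi(0,W_{\xi'(0)})$. The supremum is attained at $u_t=\nabla\varphi(t,X_t)$, and this process is a martingale with $|u_t|\le1$.
\end{lemma}

\begin{proof}
For $t<1$, the function $\varphi(t,\cdot)$ is smooth and $1$-Lipschitz. Between the jumps of $\gamma$, we have $\partial_t\varphi+\frac12\xi''(N^{-1}\Delta\varphi+\gamma|\nabla\varphi|^2)=0$. By It\^o's formula, the expectation in~\eqref{e.V} equals
\[
\E\varphi(0,W_{\xi'(0)})-\frac12\,\E\int_0^1\gamma(t)\xi''(t)\,|u_t-\nabla\varphi(t,X_t)|^2\,\d t.
\]
The feedback $u_t=\nabla\varphi(t,X_t)$ is well defined, since $\nabla\varphi$ is bounded, and is locally Lipschitz in $x$ for $t<1$. Differentiating the equation in $x$ shows that it is a martingale.
\end{proof}

Since the supremum can be restricted to $|u|\le1$, we have
\begin{equation}\label{e.lip}
|V(f,\gamma)-V(f,\gamma')|\le C\|\gamma-\gamma'\|_{L^1}.
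\end{equation}
Let $f_\cO(x):=\max_{\sigma\in\cO}x\cdot\sigma$, and
\[
\Psi_N(\gamma):=V(f_\cO,\gamma),\qquad\sP_N(\gamma):=\Psi_N(\gamma)-\frac12\int_0^1t\xi''(t)\gamma(t)\,\d t.
\]

\begin{proposition}[Approximate Parisi formula]\label{p.finite}
For every $\beta\ge2$ and every sequence of pairs $(\cM,\cO)$ with $N\to\infty$,
\[
\limsup_{N\to\infty}\Big|\E\max_\cO H-\inf_{\gamma\in\cU,\,\gamma\le\beta}\sP_N(\gamma)\Big|\le\frac{C\log\beta}\beta.
\]
\end{proposition}

\subsection{The enriched free energy}
Writing $\xi(t)=\sum_k\xi_kt^k$, we set $h(\sigma):=(\sqrt{\xi_k}\,\sigma^{\otimes k})_k$, so that $h(\sigma)\cdot h(\sigma')=\xi(\sigma\cdot\sigma')$. Fix an integer $K\ge2$. For $t\ge0$ and $0=s_0\le s_1\le\cdots\le s_K$, we put $a_l:=N(s_{l+1}-s_l)$ and define
\begin{align*}
\Phi_K(x,y)&:=\log\int\exp\big(x\cdot\sigma+y\cdot h(\sigma)\big)\,\d P(\sigma),\\
\Phi_l(x,y)&:=\frac Kl\log\E\exp\Big(\frac lK\,\Phi_{l+1}(x+B_{a_l},y)\Big),\qquad1\le l<K.
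\end{align*}
Under a reference measure, let $Z_l:=B_{Ns_l}$, let $Y$ be centered Gaussian with covariance $tN\,\mathrm{Id}$, and let $\sigma$ have law $P$, with $B$, $Y$, $\sigma$ independent. Let $\P$ be the measure with density
\begin{equation}\label{e.density}
\exp\Big(Z_K\cdot\sigma+Y\cdot h(\sigma)-\frac1K\sum_{l=1}^K\Phi_l\Big)=e^{Z_K\cdot\sigma+Y\cdot h(\sigma)-\Phi_K}\prod_{l=1}^{K-1}e^{\frac lK(\Phi_{l+1}-\Phi_l)},
\end{equation}
where $\Phi_l$ stands for $\Phi_l(Z_l,Y)$. Each factor on the right is the density of a Markov kernel. Hence $\P$ is a probability measure, under which $(Y,Z_1)$ keeps its Gaussian law. Expectations involving $(Y,Z,\sigma)$ are taken under $\P$. The enriched free energy is
\[
F(t,s):=\frac1N\,\E\,\Phi_1(Z_1,Y)-\frac{t\xi(1)}2-\frac{s_K}2.
\]

Let $\cG_l$ be generated by $(Y,Z_1,\ldots,Z_l)$. We set
\[
M_l:=\E[\sigma\mid\cG_l],\qquad M_{K+1}:=\sigma,\qquad C_l:=\Cov(\sigma\mid\cG_l),\qquad m_l:=\E|M_l|^2.
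\]
The numbers $m_l$ are continuous in $(t,s)$ and satisfy $0\le m_1\le\cdots\le m_{K+1}=1$. We denote by $R_l$ the scalar product of two copies of $\sigma$ that are conditionally independent given $\cG_l$. Differentiating the recursion gives $\nabla\Phi_l=\E[(\sigma,h(\sigma))\mid\cG_l]$ and
\begin{equation}\label{e.hess}
A_l:=\nabla_x^2\Phi_l=\sum_{j=l}^K\frac jK\,\E\big[(M_{j+1}-M_j)^{\otimes2}\mid\cG_l\big],\qquad\text{so that}\qquad\frac lKC_l\le A_l\le C_l.
\end{equation}
The same formula holds for the full Hessian, with $(\sigma,h(\sigma))$ in place of $\sigma$. In particular, $\Phi_l$ is convex.

By the heat equation and summation by parts in~\eqref{e.hess}, we have, for $0\le l<K$,
\[
\partial_{a_l}\E\Phi_1=\frac12\,\E\Big[\tr A_{l+1}+\frac lK|M_{l+1}|^2\Big]=\frac12\Big(1-\frac1K\sum_{j=l+1}^Km_j\Big).
\]
Similarly, $\partial_t\E\Phi_1=\frac N2\E\tr\nabla_y^2\Phi_1=\frac N2(\xi(1)-\frac1K\sum_l\E\xi(R_l))$. In the interior of the parameter set, we thus have
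\begin{equation}\label{e.der}
\partial_{s_l}F=-\frac{m_l}{2K},\qquad\partial_tF=-\frac1{2K}\sum_{l=1}^K\E\xi(R_l).
\end{equation}

\begin{lemma}[Concentration of the overlap]\label{l.conc}
If $t>0$ and $a_l\ge1$ for every $0\le l<K$, then
\[
\frac1K\sum_{l=1}^K\E|R_l-m_l|\le CK^{-1/12}.
\]
\end{lemma}

\begin{proof}
We write $\|\cdot\|$ for the Hilbert--Schmidt norm, and note that $\|C_l\|\le\tr C_l\le1$.

\step{Step 1: Conditional fluctuations.}
Let $1\le l<K$, and work conditionally on $\cG_l$. The logarithmic derivative in $Z_l$ of the density of $Z_{l+1}$ is $(Z_{l+1}-Z_l)/a_l-\frac lKM_l$. It is centered, so $Z_{l+1}$ has mean $Z_l+\frac lKa_lM_l$. Differentiating in $Z_l$ the means of $Z_{l+1}$ and of $M_{l+1}$, we get
\[
\Cov(Z_{l+1})=a_l\,\mathrm{Id}+\frac lKa_l^2A_l\le2a_l^2\,\mathrm{Id},\qquad\Cov(M_{l+1},Z_{l+1})=a_lA_l.
\]
Thus $a_l\|A_l\|^2=\tr\Cov(M_{l+1},A_lZ_{l+1})$, and the Cauchy--Schwarz inequality gives $\|A_l\|^2\le2\tr\Cov(M_{l+1})$. Taking expectations and using~\eqref{e.hess}, we obtain $\E\|C_l\|^2\le2(K/l)^2(m_{l+1}-m_l)$. We use this for $K^{2/3}<l<K$, and $\|C_l\|\le1$ otherwise, to find
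\begin{equation}\label{e.eta}
\eta:=\frac1K\sum_{l=1}^K\E\|C_l\|^2\le4K^{-1/3}.
\end{equation}
Given $\cG_l$, the variable $R_l$ has mean $|M_l|^2$ and variance $\|C_l\|^2+2M_l\cdot C_lM_l\le3\|C_l\|$. The average over $l$ of $\E|R_l-|M_l|^2|$ is therefore at most $CK^{-1/12}$.

\step{Step 2: Averages over windows.}
Let $w:=\lceil K^{8/9}\rceil$ and $l\le K-w+1$. With $L:=\{l,\ldots,l+w-1\}$, set
\[
U_l:=\frac1w\sum_{j\in L}|\sigma-M_j|^2.
\]
By~\eqref{e.density}, the law of $(Y,Z_1,\ldots,Z_K)$ given $\sigma$ has a density $e^{-G}$, where $\nabla^2G$ is the sum of a constant positive definite matrix and of $\frac1K\sum_j\Pi_j^{\mathsf T}(\nabla^2\Phi_j)\Pi_j$. Here $\Pi_j$ is the projection on $(Z_j,Y)$. For every vector~$v$,
\[
\nabla U_l\cdot v=-\frac2w\sum_{j\in L}(\sigma-M_j,0)\cdot(\nabla^2\Phi_j)\Pi_jv,
\]
and so, by the Cauchy--Schwarz inequality,
\[
(\nabla U_l\cdot v)^2\le\frac{4K}{w^2}\Big(\sum_{j\in L}(\sigma-M_j)\cdot A_j(\sigma-M_j)\Big)\,v\cdot(\nabla^2G)v.
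\]
The Brascamp--Lieb inequality~\cite{BL} states that the variance of a function $U$ under $e^{-G}$ is at most the mean of $\nabla U\cdot(\nabla^2G)^{-1}\nabla U$. Moreover, the simultaneous action of the group on $(Y,Z,\sigma)$ preserves $\P$ and $U_l$, and is transitive on $\cO$. Hence $\E[U_l\mid\sigma]$ is constant, and
\[
\Var U_l=\E\Var(U_l\mid\sigma)\le\frac{4K}{w^2}\sum_{j\in L}\E\tr(A_jC_j)\le\frac{4K}{w^2}\sum_{j\in L}\E\|C_j\|^2.
\]
Summing over $l$ and using~\eqref{e.eta}, we get $\frac1K\sum_l\Var U_l\le4K\eta/w\le CK^{-2/9}$.

\step{Step 3: Conclusion.}
Since $(|M_j|^2)_j$ is a submartingale, the variable $1-|M_l|^2-\E[U_l\mid\cG_l]$ is nonnegative, with mean at most $m_{l+w-1}-m_l$. Therefore
\[
\E\big||M_l|^2-m_l\big|\le(\Var U_l)^{1/2}+2(m_{l+w-1}-m_l).
\]
For the last $w-1$ values of $l$, we bound the left side by $1$. Its average over $l$ is then at most $CK^{-1/9}$. Together with Step~1, this proves the lemma.
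\end{proof}

\subsection{Proof of Proposition~\ref{p.finite}}

\begin{proof}
We set $\vartheta(r):=r\xi'(r)-\xi(r)$ and $D:=\{r\in[0,1]^K:r_1\le\cdots\le r_K\}$. Since $\xi$ is convex on $[0,1]$,
\begin{equation}\label{e.convex}
r'\xi'(r)-\xi(r')\le\vartheta(r)\qquad\text{for }r,r'\in[0,1],\text{ with equality if }r=r'.
\end{equation}

\step{Step 1: Interpolation.}
Given a continuous path $r:[0,1]\to D$, we let
\[
t(v):=\beta^2(1-v),\qquad s_l(v):=\frac lN+\beta^2\int_0^v\xi'(r_l).
\]
Along this path, $a_l\ge1$ for every $l$. By~\eqref{e.der} and Lemma~\ref{l.conc},
\begin{equation}\label{e.interp}
\frac{\d}{\d v}F(t(v),s(v))=-\frac{\beta^2}{2K}\sum_{l=1}^K\big(m_l\xi'(r_l)-\xi(m_l)\big)+O(\beta^2K^{-1/12}).
\end{equation}
By~\eqref{e.der}, dropping the terms $l/N$ at the two endpoints costs $O(K/N)$. We claim that
\begin{equation}\label{e.HL}
F(\beta^2,0)=\min_{r\in D}\Big\{F\big(0,\beta^2\xi'(r)\big)+\frac{\beta^2}{2K}\sum_{l=1}^K\vartheta(r_l)\Big\}+O\Big(\beta^2K^{-1/12}+\frac KN\Big).
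\end{equation}
The upper bound follows from~\eqref{e.interp} and~\eqref{e.convex} with a constant path. For the lower bound, we choose the path so that $r_l(v)=m_l(t(v),s(v))$. This is a differential equation for $s$ whose vector field is bounded and continuous, and does not decrease any $a_l$. It has a solution by Peano's theorem. Along this solution, the sum in~\eqref{e.interp} equals $\sum_l\vartheta(r_l(v))$. Define $\bar r\in D$ by $\xi'(\bar r_l)=\int_0^1\xi'(r_l)$. Then~\eqref{e.convex} with $r'=\bar r_l$ gives $\int_0^1\vartheta(r_l)\ge\vartheta(\bar r_l)$, and~\eqref{e.HL} follows.

\step{Step 2: Rewriting the minimum.}
Set
\[
\gamma_r(t):=\frac\beta K\,\#\{l:r_l\le t\},\qquad f_\beta(x):=\frac1{\beta N}\log\int e^{\beta Nx\cdot\sigma}\,\d P(\sigma).
\]
For $s=\beta^2\xi'(r)$, the functions $(\beta N)^{-1}\Phi_l(\beta Nx,0)$ obey the recursion~\eqref{e.phi} for $(f_\beta,\gamma_r)$. The last interval $[r_K,1)$, on which $\gamma_r=\beta$, only adds the constant $\frac\beta2(\xi'(1)-\xi'(r_K))$, since $|\sigma|=1$. By Lemma~\ref{l.control}, we have $V(f_\beta,\gamma_r)=\beta^{-1}F(0,\beta^2\xi'(r))+\frac\beta2\xi'(1)$. Since $\vartheta'(t)=t\xi''(t)$, the identity~\eqref{e.HL} becomes
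\begin{equation}\label{e.beta}
\frac1{\beta N}\E\log\int e^{\beta NH}\d P=\min_{r\in D}\Big\{V(f_\beta,\gamma_r)-\frac12\int_0^1t\xi''\gamma_r\,\d t\Big\}+O\Big(\beta K^{-1/12}+\frac KN\Big).
\end{equation}

\step{Step 3: Zero temperature.}
For $\eps\le1$, the set $\cO$ has an $\eps$-net of size at most $(3/\eps)^N$. By transitivity, each ball of radius $\eps$ centered on $\cO$ has $P$-measure at least $(\eps/3)^N$. The Lipschitz constant of $H$ on the unit ball has expectation at most $C$, since a standard Gaussian tensor of fixed order has injective norm $O(\sqrt N)$. Taking $\eps=\beta^{-2}$, we see that the left side of~\eqref{e.beta} is within $C\beta^{-1}\log\beta$ of $\E\max H$.

In the same way, $0\le f_\cO(x)-f_\beta(x)\le\beta^{-2}|x|+C\beta^{-1}\log\beta$. Since $\E|X_1|\le C\beta$ when $|u|\le1$ and $\gamma\le\beta$, replacing $f_\beta$ by $f_\cO$ in~\eqref{e.beta} costs at most $C\beta^{-1}\log\beta$. Finally, the sets $\{\gamma_r:r\in D\}$ and $\{\gamma\in\cU:\gamma\le\beta\}$ are within Hausdorff distance $\beta/K$ in $L^1$. We conclude using~\eqref{e.lip}, letting $N\to\infty$ and then $K\to\infty$.
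\end{proof}

\section{The limit of the control problem}\label{s.limit}

We return to the setting of Theorem~\ref{t.orbit}, and show that $\Psi_N$ converges to $\Psi$. We use two facts about matrices. The first is that, if $A\in\cM$ and $\rho$ is the spectral measure of an element of $\cM$, then
\begin{equation}\label{e.HW}
\min\{|A-A'|:A'\in\cM,\ \mu_{A'}=\rho\}=\cW(\mu_A,\rho).
\end{equation}
The lower bound is the Hoffman--Wielandt inequality. Equality holds when $A'$ is put in normal form by the same basis as $A$, with its eigenvalues in the same order. In particular,
\begin{equation}\label{e.fO}
f_\cO(A)=\Cor(\mu_A,\nu_d).
\end{equation}
The second fact is that $W_t$ is a Wigner matrix with $\E|W_t|^2=t$. Its operator norm has bounded moments. Moreover, if $A_d$ is deterministic and $\mu_{A_d}\to\mu$ weakly, then $\mu_{A_d+W_t}\to\mu\boxplus\mathsf s_t$ weakly in probability. This is Pastur's theorem~\cite{Pastur}. See also~\cite[Section~5.4]{AGZ} for bounded $A_d$, to which the general case reduces by a perturbation of small rank.

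\begin{lemma}[Uniform free convolution]\label{l.free}
For $t\ge0$ and $A\in\cM$, let $\delta(A):=\cW(\mu_{A+W_t},\mu_A\boxplus\mathsf s_t)$. Then $\delta(A)\le\|W_t\|_{\mathrm{op}}+2\sqrt t$, and for every $R<\infty$,
\[
\lim_{d\to\infty}\sup_{|A|\le R}\E[\delta(A)^2]=0.
\]
\end{lemma}

\begin{proof}
By Weyl's inequality, the quantile functions of $\mu_{A+W_t}$ and $\mu_A\boxplus\mathsf s_t$ are uniformly within $\|W_t\|_{\mathrm{op}}$ and $2\sqrt t$, respectively, of that of $\mu_A$. Their difference, whose $L^2$ norm is $\delta(A)$, is thus bounded by $\|W_t\|_{\mathrm{op}}+2\sqrt t$.

Now let $|A_d|\le R$, and pass to a subsequence along which $\mu_{A_d}$ converges weakly to some $\mu$. By Pastur's theorem and the weak continuity of free convolution, both measures converge weakly to $\mu\boxplus\mathsf s_t$. The difference of the quantile functions therefore tends to zero in measure, in probability. The uniform bound upgrades this to convergence in $L^2$.
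\end{proof}

\begin{proposition}[Convergence of the control problem]\label{p.limit}
For every $\gamma\in\cU$, we have $\Psi_N(\gamma)\to\Psi(\gamma)$ as $d\to\infty$.
\end{proposition}

\begin{proof}
Consider a partition $(t_j)$, and a control equal to $u_j$ on $[t_j,t_{j+1})$. With $w_j$ as in~\eqref{e.scheme}, we set $A_j:=X_{t_j}+w_ju_j$. Then $X_{t_{j+1}}$ is the sum of $A_j$ and of an independent copy of $W_{\xi'(t_{j+1})-\xi'(t_j)}$. By~\eqref{e.fO}, the expectation in~\eqref{e.V} is
\begin{equation}\label{e.value}
\E\Big[\Cor(\mu_{X_1},\nu_d)-\sum_j\frac{|A_j-X_{t_j}|^2}{2w_j}\Big].
\end{equation}

\step{Step 1: Lower bound.}
Fix a partition and $\rho_0,\ldots,\rho_{J-1}\in\cP$. Choose spectral measures $\rho_j^d$ of elements of $\cM$ with $\cW(\rho_j^d,\rho_j)\to0$. We define the control by letting $A_j$ be a matrix closest to $X_{t_j}$ among those with spectral measure $\rho^d_j$. Free convolution with $\mathsf s_t$ is continuous for $\cW$, since it is weakly continuous and adds $t$ to the second moment. Lemma~\ref{l.free} thus gives $\cW(\mu_{X_{t_j}},\mu_j)\to0$ in $L^2$. By~\eqref{e.HW}, the quantity~\eqref{e.value} converges to the expression in braces in~\eqref{e.Psi}. Hence $\liminf\Psi_N(\gamma)\ge\Psi(\gamma)$.

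\step{Step 2: Upper bound.}
Let $u^*$ be the optimal martingale of Lemma~\ref{l.control}. Fix a partition with $\max_jw_j\le\eps$, and take $u_j:=u^*_{t_j}$. Replacing $u^*$ by this control does not increase the expected cost. It moves $X_1$, in $L^1$, by at most
\[
\sum_jw_j\big(\E|u^*_{t_{j+1}}-u^*_{t_j}|^2\big)^{1/2}\le\Big(\sum_jw_j^2\Big)^{1/2}\le C_\gamma\sqrt\eps.
\]
Hence $\Psi_N(\gamma)$ exceeds~\eqref{e.value} by at most $C_\gamma\sqrt\eps$.

Set $\rho_j:=\mu_{A_j}$, and define the random measures $\mu_j$ by~\eqref{e.scheme}. Since $|A_j|$ is bounded in $L^2$, Lemma~\ref{l.free}, applied conditionally on $A_{j-1}$ (and with $A=0$ if $j=0$), shows that $\delta_j:=\cW(\mu_{X_{t_j}},\mu_j)$ tends to zero in $L^2$. By~\eqref{e.HW}, we have $\cW(\mu_j,\rho_j)\le|A_j-X_{t_j}|+\delta_j$. Up to an error $o(1)$, the quantity~\eqref{e.value} is therefore at most the expectation of a competitor in~\eqref{e.Psi}. This gives $\limsup\Psi_N(\gamma)\le\Psi(\gamma)+C_\gamma\sqrt\eps$, and we let $\eps\to0$.
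\end{proof}

\section{Identification of the limit energy}\label{s.proof}

We first combine the two previous sections, and then transfer the result to fermions.

\begin{proof}[Proof of Theorem~\ref{t.orbit}]
The set $\{\gamma\in\cU:\gamma\le\beta\}$ is totally bounded in $L^1$. By~\eqref{e.lip} and Proposition~\ref{p.limit}, the convergence of $\sP_N$ to $\sP$ is uniform on this set. We insert this in Proposition~\ref{p.finite} and let $\beta\to\infty$.
\end{proof}

The energy of a Gaussian state has the covariance~\eqref{e.cov} only to leading order. The next lemma shows that this is enough.

\begin{lemma}[Stability]\label{l.stab}
In the setting of Theorem~\ref{t.orbit}, let $\widetilde H$ be a centered Gaussian field on $\cO$ with variance $O(1/N)$. Assume that $N\,\E(\widetilde H(\sigma)-\widetilde H(\sigma'))^2$ is at most $C|\sigma-\sigma'|^2$, and equals $2\xi(1)-2\xi(\sigma\cdot\sigma')+o(1)$, uniformly over $\sigma,\sigma'$. Then $\max_\cO\widetilde H\to\mathsf E(\xi,\nu)$ in probability.
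\end{lemma}

\begin{proof}
Take an $\eps$-net of $\cO$ of size at most $(3/\eps)^N$. By Dudley's bound, restricting $H$ or $\widetilde H$ to the net changes the expected maximum by at most $C\eps\sqrt{\log(3/\eps)}$. By~\cite{Chatterjee}, if the mean squared increments of two centered Gaussian vectors of length $k$ differ by at most $\delta$, then their expected maxima differ by at most $\sqrt{\delta\log k}$. On the net, this bound is $o(1)$. Letting $\eps\to0$, we obtain $\E\max\widetilde H\to\mathsf E(\xi,\nu)$. The maximum has variance $O(1/N)$ by Gaussian concentration.
\end{proof}

\begin{proof}[Proof of~\eqref{e.main}]
We use the following standard facts, see~\cite[Section~4.1]{HSHT}. Every Gaussian state is a mixture of pure Gaussian states. The pure ones are parametrized by the real antisymmetric orthogonal $2n\times2n$ matrices $\Omega$, and by Wick's formula, the expectation of $C_I$ in such a state is the Pfaffian $\Pf\Omega_I$. The matrices $\sigma=\mathrm i\Omega$ form the orbit $\cO$ in the purely imaginary case, with $d=2n$, $N=n(2n-1)$, and $\nu_d=\frac12(\delta_{-1}+\delta_1)$. Therefore
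\[
\Lambda_n=\Big(\frac{Nn^p}{p!\binom{2n}q}\Big)^{1/2}\max_\cO\widetilde H,\qquad\widetilde H(\sigma):=\Big(\frac{p!}{Nn^p}\Big)^{1/2}\sum_{|I|=q}J_I\Pf\Omega_I.
\]
The minor summation formula for Pfaffians reads, as an identity of power series in $z$,
\[
\sum_{|I|\text{ even}}z^{|I|/2}\Pf\Omega_I\Pf\Omega'_I=\det(1+z\sigma\sigma')^{1/2}=\exp\Big(\sum_{k\ge1}\frac{(-1)^{k-1}z^k}{2k}\tr\big((\sigma\sigma')^k\big)\Big).
\]
Each trace is at most $2n$ in absolute value, and $\tr(\sigma\sigma')=2n\,\sigma\cdot\sigma'$. The coefficient of $z^p$ is thus $(n\,\sigma\cdot\sigma')^p/p!+O(n^{p-1})$. That is, uniformly over $\cO$,
\[
N\,\E[\widetilde H(\sigma)\widetilde H(\sigma')]=(\sigma\cdot\sigma')^p+O(1/n).
\]
Moreover, the vector $(\Pf\Omega_I)_{|I|=q}$ is the image of $\Omega^{\otimes p}$ under an antisymmetrization map whose norm depends only on $p$. This gives $N\,\E(\widetilde H(\sigma)-\widetilde H(\sigma'))^2\le C|\sigma-\sigma'|^2$. By Lemma~\ref{l.stab}, $\max\widetilde H\to\mathsf e_p$ in probability. Finally, $Nn^p/\binom{2n}q$ is equivalent to $2^{1-q}q!\,n^{2-p}$.
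\end{proof}

The same argument applies when the number of particles is conserved. Let $a_1,\ldots,a_n$ be fermionic annihilation operators, and let $a_I$ be their ordered product over $I$. For $p\ge2$, let $T$ be a Gaussian Hermitian matrix indexed by the $p$-element subsets of $\{1,\ldots,n\}$, centered and with $\E[(\tr TA)^2]=\tr A^2$ for every Hermitian $A$.

\begin{corollary}[Slater determinants]
Let $k/n\to\kappa\in(0,1)$, and let $\Lambda_{n,k}$ be the largest expectation of $\sum_{I,I'}T_{II'}a_I^*a_{I'}$ in a Slater determinant with $k$ particles. Let $\nu_\kappa$ be the Bernoulli law with parameter $\kappa$, centered and scaled to unit variance, and let $\xi_\kappa(t):=(\kappa^2+\kappa(1-\kappa)t)^p-\kappa^{2p}$. With $\cP$ the full class, we have, in probability,
\[
\lim_{n\to\infty}n^{-1-p/2}\Lambda_{n,k}=(p!)^{-1/2}\,\mathsf E(\xi_\kappa,\nu_\kappa).
\]
\end{corollary}

\begin{proof}
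The Slater determinant associated with a projection $Q$ of rank $k$ has energy $\tr(T\,Q^{\wedge p})$. With $\kappa_n:=k/n$, we write $Q=\kappa_n+\sqrt{\kappa_n(1-\kappa_n)}\,\sigma$, so that $\sigma$ ranges over an orbit of traceless Hermitian matrices, and $N=n^2$. By Newton's identities, the covariance of the energy is
\[
\tr\big((QQ')^{\wedge p}\big)=\frac{(\tr QQ')^p}{p!}+O(n^{p-1})=\frac{n^p}{p!}\big(\xi_\kappa(\sigma\cdot\sigma')+\kappa^{2p}+o(1)\big).
\]
The Lipschitz bound on the increments holds because $Q^{\wedge p}$ is a compression of $Q^{\otimes p}$. We conclude by Lemma~\ref{l.stab}.
\end{proof}

\section{One-step replica symmetry breaking for large $q$}\label{s.1rsb}

We now prove the remaining assertions of Theorem~\ref{t.main}. We study the optimal martingale for a constant $\gamma$, and then use it as a competitor for every other $\gamma$. Throughout, $\cM$ is the purely imaginary space with $d=2n$, $\nu_d=\frac12(\delta_{-1}+\delta_1)$, and $\xi(t)=t^p$. Constants $C$ are universal.

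We have $f(A):=f_\cO(A)=\int|x|\,\d\mu_A(x)$, and $\nabla f(A)=\sgn A$ when $A$ is invertible. We change time to $r=t^{p-1}$, and set $\tilde\gamma(r):=\sqrt p\,\gamma(r^{1/(p-1)})$. By Brownian scaling and the homogeneity of $f$,
\begin{equation}\label{e.rescaled}
\frac{\sP_N(\gamma)}{\sqrt p}=\sup_u\E\Big[f\Big(W_1+\int_0^1\tilde\gamma u\Big)-\frac12\int_0^1\tilde\gamma|u|^2\Big]-\frac12\int_0^1\tilde\gamma(r)\,r^{\frac1{p-1}}\,\d r.
\end{equation}

\subsection{The one-matrix model}
Suppose that $\tilde\gamma$ is a constant $\theta>0$. By Lemma~\ref{l.control}, the supremum in~\eqref{e.rescaled} is $g_N(\theta)/\theta$, where
\[
g_N(\theta):=\frac1N\log\E e^{N\theta f(W_1)}.
\]
The optimal process $X_r=W_r+\theta\int_0^ru$ is a Doob transform: its law is that of $W$ tilted by $e^{N\theta f(W_1)}$. The optimal control is $u_r=\E[\sigma\mid X_r]$, where $\sigma:=\sgn X_1$. We set
\[
\Gamma_N(r):=\E|u_r|^2,
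\]
which is a nondecreasing function with values in $[0,1]$. Since $\E f(X_1)=g_N'(\theta)$, the optimality of $u$ reads $g_N/\theta=g_N'-\frac\theta2\int_0^1\Gamma_N$. Equivalently,
\begin{equation}\label{e.L}
\theta^2\int_0^1(1-\Gamma_N)=2\Big(g_N(\theta)-\frac{\theta^2}2\Big)-2\theta\big(g_N'(\theta)-\theta\big).
\end{equation}

By Weyl's integration formula, the positive eigenvalues $x_1>\cdots>x_n$ of $X_1$ have a density proportional to
\begin{equation}\label{e.gas}
\mathbf 1_{\{x_n>0\}}\prod_{i<j}(x_i+x_j)^2\ \times\ \prod_{i<j}(x_i-x_j)^2\exp\Big(-\frac{2n-1}2\sum_i(x_i-\theta)^2\Big).
\end{equation}
In the variables $x_i^2$, this is a log-gas on the half-line. The normalized logarithm of the partition function of such a gas converges to the value of the associated equilibrium problem~\cite[Section~5.5]{HP}. Hence $g_N$ converges to the function $g$ in~\eqref{e.g}, and the convergence is locally uniform by convexity. The constant $\frac34$ in~\eqref{e.g} is fixed by $g(0)=0$, the maximizer at $\theta=0$ being $\mathsf s_1$.

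We will need the estimate
\begin{equation}\label{e.gasym}
\Big|g(\theta)-\frac{\theta^2}2-\frac12\log\theta\Big|\le C,\qquad\theta\ge1.
\end{equation}
To see it, let $\mu_+$ be the law of $|x|$ under $\mu$, and let $v^2:=\int(x-\theta)^2\d\mu_+$. The expression in braces in~\eqref{e.g} is
\[
\frac{\theta^2}2-\frac{v^2}2+\frac12\iint\big(\log|x-y|+\log(x+y)\big)\,\d\mu_+(x)\d\mu_+(y).
\]
By Jensen's inequality, the double integral is at most $\log(2v)+\log(2\theta+2v)$, which gives the upper bound. The uniform measure on $[\theta,\theta+1]$ gives the lower bound.

\begin{lemma}[Bounds on the optimal martingale]\label{l.Gamma}
For $\theta\ge4$, we have $\theta\le g_N'(\theta)\le\theta+1/\theta$, and
\begin{align}
1-\Gamma_N(r)&\le\frac{16(1-r)}{\theta^2r}+o(1),&&0<r\le1,\label{e.late}\\
\Gamma_N(r)&\le C\theta\sqrt r,&&0<r\le\tfrac12,\label{e.early}
\end{align}
where $o(1)$ tends to zero as $n\to\infty$, uniformly over $\theta$ and $r$.
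\end{lemma}

\begin{proof}
\step{Step 1: The spectral gap.}
The second factor in~\eqref{e.gas} is the density of the ordered eigenvalues of a GUE matrix shifted by $\theta$, whose smallest eigenvalue converges to $\theta-\sqrt2$. This density is log-supermodular, and the first factor is nondecreasing in each variable. By the FKG inequality for such densities~\cite{KR}, the vector $(x_i)$ stochastically dominates the shifted GUE eigenvalues. It follows that $g_N'(\theta)=\E\frac1n\sum_ix_i\ge\theta$, and that $\P(x_n<\theta/2)=o(1)$.

Since $f$ is homogeneous, integration by parts gives $\E|X_1|^2=1+\theta g_N'(\theta)$. As $f(A)\le|A|$, we deduce that $(g_N')^2\le1+\theta g_N'$. This yields $g_N'\le\theta+1/\theta$ and $\E|X_1|^2\le\theta^2+2$.

\step{Step 2: Proof of~\eqref{e.late}.}
Given $X_1$, the process $X$ is a Brownian bridge. Hence $X_r/r=X_1+W'_\tau$, where $\tau:=(1-r)/r$ and $W'$ is an independent copy of $W$. For real numbers with $|x|\ge\theta/2$, we have $|\sgn x-\sgn y|\le4|x-y|/\theta$. We take matrix elements between the eigenvectors of $X_1$ and those of $X_r$, and obtain
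\[
|\sgn X_1-\sgn X_r|\le\frac4\theta\,|W'_\tau|\qquad\text{on the event }\{x_n\ge\theta/2\}.
\]
Since $1-\Gamma_N(r)=\E|\sigma-\E[\sigma\mid X_r]|^2\le\E|\sigma-\sgn X_r|^2$, this proves~\eqref{e.late}.

\step{Step 3: Proof of~\eqref{e.early}.}
Let $\sigma'$ be a conditionally independent copy of $\sigma$ given $X_r$, so that $\Gamma_N(r)=\E[\sigma\cdot\sigma']$. Both matrices have law $P$. By data processing and the standard bound for the Gaussian channel, their mutual information satisfies
\[
I(\sigma;\sigma')\le I(X_1;X_1+W'_\tau)\le\frac{N\,\E|X_1|^2}{2\tau}\le CN\theta^2r.
\]
For fixed $\sigma,\sigma'\in\cO$, the map $O\mapsto(O\sigma O^{\mathsf T})\cdot\sigma'$ has mean zero on $SO(d)$ when $d\ge4$. It is $2d^{-1/2}$-Lipschitz for the Hilbert--Schmidt distance. A $1$-Lipschitz function on $SO(d)$ is sub-Gaussian with variance parameter $C/d$, see~\cite[Section~4.4.2]{AGZ}. Therefore $\iint e^{\lambda N\sigma\cdot\sigma'}\d P\,\d P\le e^{C\lambda^2N}$ for every $\lambda>0$. The entropy inequality then gives
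\[
\lambda N\,\Gamma_N(r)\le I(\sigma;\sigma')+C\lambda^2N,
\]
and we choose $\lambda=\theta\sqrt r$.
\end{proof}

\subsection{End of the proof of Theorem~\ref{t.main}}

\begin{proof}
\step{Step 1: Choice of $\theta$.}
By~\eqref{e.L}, \eqref{e.gasym} and Lemma~\ref{l.Gamma}, there is a constant $C_0\ge1$ such that, for every $p$ and all large~$n$,
\[
\Big|\theta^2\int_0^1(1-\Gamma_N)-\log\theta\Big|\le C_0,\qquad4\le\theta\le p.
\]
The integral is continuous in $\theta$, by~\eqref{e.L}. For $p$ large, it is larger than $1/p$ at $\theta=e^{C_0+1}$, and smaller than $1/p$ at $\theta=p$. We choose $\theta_N$ between these two values so that it equals $1/p$, and from now on $\Gamma_N$, $u$ and $\sigma$ refer to $\theta_N$.

Along a subsequence, $\theta_N$ converges to some $\theta$, and $\Gamma_N$ converges pointwise to a nondecreasing function $\Gamma$. This function satisfies~\eqref{e.late} without the error term, as well as~\eqref{e.early}. Moreover,
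\begin{equation}\label{e.theta}
\int_0^1(1-\Gamma)=\frac1p,\qquad\Big|\frac{\theta^2}p-\log\theta\Big|\le C_0.
\end{equation}
Since $\log\theta\ge C_0+1$, we have $\theta^2\ge p$. Hence $\theta$ and $\theta^2/p$ tend to infinity with $p$.

\step{Step 2: The optimality condition.}
We show that, for $p$ large,
\begin{equation}\label{e.obstacle}
\int_r^1(1-\Gamma(s))\,\d s\le\int_r^1\big(1-s^{\frac1{p-1}}\big)\,\d s\qquad\text{for every }r\in[0,1].
\end{equation}
At $r=0$, both sides equal $1/p$. We will use the elementary bounds
\[
\frac{1-s}{p-1}\le1-s^{\frac1{p-1}}\le\frac{\log(1/s)}{p-1}.
\]
For $s\ge\frac12$, the bound~\eqref{e.late} gives $1-\Gamma(s)\le32(1-s)/\theta^2\le(1-s)/(p-1)$. This proves~\eqref{e.obstacle} for $r\ge\frac12$.

Next, let $r_1:=\theta^{-1/200}$. For $r_1\le r\le\frac12$, the right side of~\eqref{e.obstacle} is at least $1/(8p)$. By~\eqref{e.late} and~\eqref{e.theta}, the left side is at most
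\begin{equation}\label{e.r1}
\int_{r_1}^1(1-\Gamma)\le\frac{16\log\theta}{200\,\theta^2}\le\frac1{8p}.
\end{equation}

For $r<r_1$, we prove the equivalent inequality $\int_0^r(1-\Gamma)\ge\int_0^r(1-s^{1/(p-1)})\,\d s$. Since $1-\Gamma$ is nonincreasing, \eqref{e.theta} and~\eqref{e.r1} show that the left side is at least $7r/(8pr_1)$. The right side is at most $r(1+\log(1/r))/(p-1)$. This suffices when $r\ge\theta^{-8}$ and $\theta$ is large. Finally, for $s\le\theta^{-8}$, the bound~\eqref{e.early} gives $\Gamma(s)\le Cs^{3/8}\le s^{1/(p-1)}$, which covers the remaining values of $r$.

\step{Step 3: Comparison with an arbitrary $\gamma$.}
Let $\gamma\in\cU$. We use the martingale $u$ as a competitor in~\eqref{e.rescaled}, and bound $f(x)$ from below by $\sigma\cdot x$. Since $\E[\sigma\cdot u_r]=\Gamma_N(r)$, we get
\[
\frac{\sP_N(\gamma)}{\sqrt p}\ge\E[\sigma\cdot W_1]+\frac12\int_0^1\tilde\gamma(r)\big(\Gamma_N(r)-r^{\frac1{p-1}}\big)\,\d r,
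\]
with equality when $\tilde\gamma\equiv\theta_N$. We subtract the two relations and pass to the limit, using Proposition~\ref{p.limit} and~\eqref{e.lip}:
\[
\sP(\gamma)-\sP\Big(\frac\theta{\sqrt p}\Big)\ge\frac{\sqrt p}2\int_0^1(\tilde\gamma(r)-\theta)\big(\Gamma(r)-r^{\frac1{p-1}}\big)\,\d r.
\]
The function $\tilde\gamma-\theta$ is a constant plus a nonnegative combination of indicators of intervals $[r,1)$. The right side is therefore nonnegative, by~\eqref{e.obstacle} and its equality case at $r=0$. Hence the constant $\theta/\sqrt p$ minimizes $\sP$.

By~\eqref{e.rescaled}, the value of $\sP$ at any constant $\theta'/\sqrt p$ is $\sqrt p\,\big(g(\theta')/\theta'-\frac{p-1}{2p}\theta'\big)$. This proves~\eqref{e.1rsb}. Finally, by~\eqref{e.gasym} and~\eqref{e.theta},
\[
\mathsf e_p=\frac{\sqrt p}\theta\Big(g(\theta)-\frac{\theta^2}2+\frac{\theta^2}{2p}\Big)=\frac{\theta}{\sqrt p}+O\Big(\frac{\sqrt p}\theta\Big).
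\]
Thus $\mathsf e_p^2=\log\theta+O(1)$, and~\eqref{e.theta} gives $\log\theta=\frac12\log(p\log p)+O(1)$.
\end{proof}

\end{document}
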